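# Every Linear Sketch Can Be Made Adversarially Robust

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every estimation problem with an $s$-bit linear sketch has an adversarially robust streaming algorithm with the same accuracy that uses $s^3\cdot\mathrm{polylog}(ms)$ bits on streams of $m$ insertions and deletions. Earlier general transformations either paid a polynomial in $m$ or lost in the approximation factor. A refinement gives a robust $(1+\varepsilon)$-approximation of the frequency moment $F_p$, for every $p>2$, in nearly optimal space $n^{1-2/p}\,\mathrm{poly}(\varepsilon^{-1}\log nm)$. We also show that a polynomial loss in $s$ is unavoidable in general: some problems with $s$-bit linear sketches need $\Omega(s^2/\log s)$ bits to solve robustly.

## 1. Introduction

In the turnstile model, a vector $x\in\mathbb Z^n$ starts at $0$ and receives $m$ updates $x_i\leftarrow x_i+\Delta$, with $|\Delta|\le \mathrm{poly}(n)$. An algorithm outputs an answer after each update. It is *robust*, with failure probability $\delta$, if all its answers are correct with probability at least $1-\delta$ even when the updates are chosen by an adversary who sees the earlier answers.

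Essentially all known non-robust algorithms in this model are linear sketches, and under suitable hypotheses this is without loss of generality [LNW14]. A basic question is therefore whether everything that can be sketched in small space can also be estimated robustly in small space. We show that it can.

### 1.1 Previous results

**Transformations that preserve accuracy.** Ben-Eliezer, Jayaram, Woodruff and Yogev [BJWY20] make an algorithm robust at the cost of a factor $\lambda$ in space. Here $\lambda$ is the number of times the answer can change noticeably. Hassidim, Kaplan, Mansour, Matias and Stemmer [HKMMS20] reduced this factor to $\tilde O(\sqrt\lambda)$ using differential privacy. Refinements appear in [WZ21, ACSS23].

With deletions, $\lambda$ can be $\Theta(m)$. For arbitrary streaming algorithms, a polynomial dependence on $m$ is necessary [KMNS21]. Linear sketches themselves can be broken by adaptive attacks [HW13, G25].

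**Specific problems.** For $m=\mathrm{poly}(n)$, Gribelyuk, Lin, Woodruff, Yu and Zhou recently obtained robust $(1+\varepsilon)$-approximations in $\mathrm{poly}(\varepsilon^{-1}\log n)$ space for $F_2$ [G26a], and then for $F_p=\sum_i|x_i|^p$ with $0\le p\le2$ [G26b]. For $F_2$ the space is now $\tilde O(\varepsilon^{-2})$ [G26c]. These algorithms rely on Hilbert-space geometry.

For $p>2$, the known robust $(1+\varepsilon)$-approximations use space polynomial in $m$ [HKMMS20, BEO22]. To our knowledge, no $o(n)$ bound was known for streams of arbitrary polynomial length.

**Transformations that lose accuracy.** For sketchable functions with an approximate triangle inequality, [G26a] gives a $2^{O(C)}$-approximation with space overhead $\tilde O(n^{1/C})$. The "weak equivalence theorem" of [G26b] applies to norms. It turns an $s$-bit sketch with approximation $D$ into a non-uniform robust algorithm with space $\mathrm{poly}(s,\log n)$ and approximation $O(sD)$.

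### 1.2 New results

An *estimation problem* assigns to each $x$ an interval $I(x)\subseteq\mathbb R$ of correct answers. This covers multiplicative approximation, additive approximation and promise decision problems.

An *$s$-bit linear sketch* consists of a finite abelian group $G$, homomorphisms $A_r:\mathbb Z^n\to G$ indexed by a uniformly random seed $r$, and decoders $\mathrm{Dec}_r:G\to\mathbb R$. Seeds, group elements and fixed-point outputs take at most $s$ bits each. Updating, adding, enumerating and decoding group elements take $O(s)$ working space. The sketch *solves* the problem if
$$\Pr_r[\mathrm{Dec}_r(A_rx)\in I(x)]\ge 2/3$$
for every fixed $x$ that the stream can reach. Integer matrices fit this definition after reduction modulo a large number. Long seeds can be shortened to $O(\log nm)$ bits, non-uniformly, by Newman's argument [New91].

**Theorem 1.** *If an estimation problem is solved by an $s$-bit linear sketch, then the same problem has a robust algorithm with failure probability $\delta$ that uses $O(s^3\log^9(ms/\delta))$ bits.*

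No structure is assumed of the problem, and no accuracy is lost. In particular, on streams of polynomial length, every estimation problem with a polylogarithmic sketch has a polylogarithmic robust algorithm. This recovers the polylogarithmic space bounds for $F_p$, $p\le2$. It also covers, for example, the sketchable symmetric norms of [BBCKY17] and the weight of a Euclidean minimum spanning tree in constant dimension [FIS05]. The theorem extends to all mergeable sketches (Section 4).

For large moments, we avoid the cubic loss.

**Theorem 2.** *Fix $p>2$. There is a robust algorithm that $(1\pm\varepsilon)$-approximates $F_p$ with failure probability $1/(nm)$, using*
$$n^{1-2/p}\cdot(\varepsilon^{-1}\log nm)^{O(p)}$$
*bits and $\mathrm{poly}(nm/\varepsilon)$ time per update.*

The factor $n^{1-2/p}$ is necessary even without an adversary [CKS03].

The algorithm of Theorem 1 uses space superlinear in $s$ and time exponential in $s$. The space cannot be made nearly linear, and under a standard assumption the time cannot be made polynomial.

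**Theorem 3.** *The following hold for families of problems with $n,m=\mathrm{poly}(s)$, and failure probability $1/3$.*

*(a) There is an estimation problem with an $s$-bit linear sketch for which every robust algorithm needs $\Omega(s^2/\log s)$ bits.*

*(b) If one-way functions exist, then for every constant $c$ there is an estimation problem with a polynomial-time $s$-bit linear sketch for which every polynomial-time robust algorithm needs more than $s^c$ bits.*

### 1.3 The idea

Suppose we draw a fresh seed $r$ when the current vector is $b$. From then on we can maintain $A_r(x-b)$. The only missing information is the $s$-bit value $A_rb$.

We learn this value by multiplicative weights over $G$, conceptually for all seeds at once. An older collection of seeds tells the learners when their average prediction is too high or too low. The state of the learner for seed $r$ depends only on these signs and on its own sketches of a few later vectors. We can therefore run it on any sampled seed, and the average prediction is a statistical query about seeds.

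Moreover, a learner's hypothesis is again a distribution over $G$. A younger learner can learn it with the same mistake bound, so $\log m$ generations can be stacked without any growth in complexity.

Several ingredients are borrowed. Treating seeds as a private database is the idea of [HKMMS20]. The hierarchy of learners and correctors, in which lower levels restart when an upper learner changes, is from [G26a]. Combining multiplicative weights with private threshold tests is due to Hardt and Rothblum [HR10]. The new ingredient is learning separately for each seed inside the sketch space, which removes the need for any geometry.

## 2. A private checker

The following lemma is standard in adaptive data analysis; compare the reusable holdout of [DFHPRR15].

**Lemma 4.** *Let $\eta,\beta\in(0,1/2)$, $\theta\ge0$ and $m,M\ge1$. There is a mechanism, the* checker, *that draws*
$$k=O\big(\sqrt M\,\eta^{-2}\log^{3/2}(m/\eta\beta)\big)$$
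*independent seeds and then receives up to $m$ adaptively chosen pairs $(H,a)$. Here $H$ maps seeds to $[0,1]$, and $a\in\mathbb R$. The checker evaluates $H$ only on its own seeds. It either accepts, or objects and returns a number $a'$. It halts after $M$ objections. With probability at least $1-\beta$, all its replies satisfy:*

- *if it accepts, then $|\mathbb E_rH(r)-a|\le\theta+\eta$;*
- *if it objects, then $|\mathbb E_rH(r)-a|\ge\theta-\eta$ and $|\mathbb E_rH(r)-a'|\le\eta$.*

*Proof.* Let $\bar H$ be the sample mean of $H$. Run AboveThreshold [DR14], with privacy parameter $\varepsilon_0$ and threshold $\theta$, on the quantities $|\bar H-a|$, which have sensitivity $1/k$. When it fires, object, return $a'=\bar H+\mathrm{Lap}(1/k\varepsilon_0)$, and restart it.

This composes at most $2M$ mechanisms that are $\varepsilon_0$-differentially private. Put $\varepsilon_1=\eta/36$ and $\delta_1=\varepsilon_1\beta/(2m)$. By advanced composition [DR14], the interaction is $(\varepsilon_1,\delta_1)$-private for some $\varepsilon_0=\Theta(\eta/\sqrt{M\log(1/\delta_1)})$.

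The generalization theorem of [BNSSSU16] says that, for $k\ge\varepsilon_1^{-2}\log(4\varepsilon_1/\delta_1)$, a $[0,1]$-valued query produced by such an interaction satisfies $|\bar H-\mathbb EH|\le18\varepsilon_1$ except with probability $\delta_1/\varepsilon_1$. Thus all $m$ queries satisfy $|\bar H-\mathbb EH|\le\eta/2$, except with probability $\beta/2$.

There are $O(m)$ Laplace variables, each of scale $O(1/k\varepsilon_0)$. For the stated $k$, all have magnitude at most $\eta/4$, except with probability $\beta/2$. These two events imply the claims. ∎

As usual, one can round $H$ and use discrete noise, so the checker's own bookkeeping takes logarithmic space.

## 3. The tracking theorem

Theorems 1 and 2 follow from a single result. Let $A_r:\mathbb Z^n\to G$ be as in an $s$-bit linear sketch, with decoders $\varphi_r:G\to[0,1]$. Define
$$f(x)=\mathbb E_r\,\varphi_r(A_rx).$$
In each of $m\ge2$ rounds, an adaptive adversary makes any number of updates and then queries $f$ at the current vector. The queried vectors are promised to lie in a set $X$ containing $0$.

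**Definition.** A set $\mathcal N\subseteq G$ containing $0$ is a *$(\gamma,\zeta)$-net* for $X$ if the following holds for all $x,x'\in X$. With probability at least $1-\gamma$ over $r$, there is $z\in\mathcal N$ such that
$$\big|\varphi_r(z+u)-\varphi_r(A_r(x-x')+u)\big|\le\zeta\,\varphi_r(A_r(x-x')+u)\quad\text{for all }u\in G.$$

The whole group is always a $(0,0)$-net. Write $\mathcal N_0=\{0\}$ and $\mathcal N_{\ell+1}=\mathcal N_\ell+\mathcal N$. We assume these sets can be enumerated in space $O(s)$, as they can in both applications.

**Theorem 5.** *Suppose $f\le\bar f$ on $X$, where $0<\alpha\le\bar f\le1$. Put $L=\lceil\log_2m\rceil$ and $\eta=\alpha/(5L+2)$. Let $\mathcal N$ be an $(\eta,\eta/(2\bar f))$-net for $X$, and let $d=1+\ln|\mathcal N_L|$. There is an algorithm using*
$$O\big(s\,d^2\alpha^{-6}\log^9(m/\alpha\delta)\big)$$
*bits such that, with probability at least $1-\delta$, every answer given before the first query outside $X$ is within $\alpha$ of $f(x)$.*

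### 3.1 The algorithm

Set
$$K=\lceil2d/\eta^2\rceil,\qquad M=(K+1)(K+2)+1,\qquad\theta_\ell=5(L-\ell)\eta.$$

At all times there is one *node* at each level $\ell=0,\dots,L$. The node at level $\ell+1$ is the *child* of the node at level $\ell$. A node at level $\ell$ has:

- a *base* $b$, which is the value of $x$ when the node was created;
- a list of *records* $(q_j,\sigma_j)\in\mathbb Z^n\times\{\pm1\}$, initially empty;
- its own checker, created with fresh seeds, with threshold $\theta_\ell$, accuracy $\eta/2$, budget $M$ and failure probability $\delta/((L+1)m)$.

For every seed $r$, whether sampled or not, the node defines a distribution on $\mathcal N_\ell$:
$$\mu_r(y)\ \propto\ \exp\Big(\eta\sum_j\sigma_j\,\varphi_r(y+A_rq_j)\Big).$$
Its *prediction* $h(x)$ is given by
$$H_x(r)=\mathbb E_{y\sim\mu_r}\,\varphi_r\big(y+A_r(x-b)\big),\qquad h(x)=\mathbb E_r\,H_x(r).$$
The node at level $0$ has base $0$ and is never replaced. Since $\mathcal N_0=\{0\}$, its prediction is exactly $f(x)$.

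The vectors $b$ and $q_j$ are not stored. A node stores its signs $\sigma_j$. For each of its checker's seeds $r$, it also stores $r$, the running sketch $A_r(x-b)$, and the sketches $A_rq_j$.

From these data it computes an approximation $\tilde H_x(r)\in[0,1]$ to $H_x(r)$. We require only that the computation be deterministic and satisfy
$$|\mathbb E_r\tilde H_x(r)-h(x)|\le\eta/2.\tag{1}$$
Enumerating $\mathcal N_\ell$ achieves this in $O(s+K)$ working space.

**Round $t$.** After processing the updates, do the following.

1. Set $a_{L+1}=0$. For $\ell=L,L-1,\dots,0$, the node at level $\ell$ gives $(\tilde H_x,a_{\ell+1})$ to its checker. If the checker accepts, set $a_\ell=a_{\ell+1}$. Otherwise let $a_\ell$ be the number it returns.
2. Output $a_0$.
3. If some level below $L$ in index objected, let $\ell^*$ be the smallest such index. The node at level $\ell^*+1$, with base $b$, appends the record
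$$\big(x-b,\ \operatorname{sign}(a_{\ell^*}-a_{\ell^*+1})\big)$$
by copying its running sketches. Abort if it now has more than $K$ records. Replace the nodes at all levels $\ell\ge\ell^*+2$ by new nodes.
4. Replace the node at each level $\ell\ge1$ for which $2^{L-\ell}$ divides $t$.

Whenever a node is replaced or receives a record, its child is replaced. Hence **throughout a node's life, its parent and its parent's records stay fixed**.

### 3.2 Proof of Theorem 5

We stop the game just before the first query outside $X$. All bases then lie in $X$.

**Step 1: no checker exhausts its budget.** A node at level $L$ lives for one round. Consider a node $v$ at level $\ell<L$. Its life lies within a dyadic block of $2^{L-\ell}$ rounds. During that life, its child is replaced only when $v$ receives a record or at the midpoint of the block. So $v$ has at most $K+2$ children.

If $v$ objects and $\ell^*=\ell$, its child receives a record. If $v$ objects and $\ell^*<\ell$, its child is replaced. Thus $v$ objects at most $K+1$ times per child, and fewer than $M$ times in total.

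**Step 2: all replies are valid.** Fix a level and a creation time, and consider the node created there, if any. Its seeds are independent of the past. They influence the adversary and the other nodes only through its checker's replies.

The function $\tilde H_x$ is determined by $x$, $b$ and the records. These are determined by the stream and the replies of the checkers. So the rest of the system is a legitimate source of adaptive queries in Lemma 4.

At most $(L+1)m$ nodes are ever queried. By a union bound, with probability at least $1-\delta$ all of them satisfy the conclusion of Lemma 4. Assume this from now on. The rest of the argument is deterministic.

Write $h_\ell$ for the prediction of level $\ell$ in a given round. By (1):
$$\begin{aligned}
\text{level }\ell\text{ accepts}&\implies|h_\ell-a_{\ell+1}|\le\theta_\ell+\eta,\\
\text{level }\ell\text{ objects}&\implies|h_\ell-a_{\ell+1}|\ge\theta_\ell-\eta\ \text{ and }\ |h_\ell-a_\ell|\le\eta.
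\end{aligned}\tag{2}$$

**Step 3: the answers are accurate.** In both cases of (2),
$$|a_\ell-h_\ell|\le\theta_\ell+\eta.\tag{3}$$
For $\ell=0$ this gives $|a_0-f(x)|\le(5L+1)\eta\le\alpha$.

**Step 4: the algorithm never aborts.** Fix a node $w$ at level $\ell+1$ with parent $v$. Let their bases be $b_w,b_v$, their distributions $\mu^w_r,\mu^v_r$, and their predictions $h_w,h_v$.

Consider a round in which $w$ receives a record $(x-b_w,\sigma)$. Then $v$ objected. Since $\theta_\ell\ge5\eta$, (2) shows that $\sigma$ is also the sign of $h_v(x)-a_{\ell+1}$. Combining (2) with (3) at level $\ell+1$ gives
$$\sigma\big(h_v(x)-h_w(x)\big)\ge(\theta_\ell-\eta)-(\theta_{\ell+1}+\eta)=3\eta.\tag{4}$$
No level of smaller index objected, so $a_\ell=a_0$. Therefore
$$h_v(x)\le a_0+\eta\le f(x)+\alpha\le2\bar f.\tag{5}$$

We now define the target that $w$ learns. For each seed $r$, let $z_r\in\mathcal N$ be a net point for the pair $b_w,b_v$, and put $z_r=0$ if there is none. Let $\nu_r$ be the law of $y+z_r$ for $y\sim\mu_r^v$. This distribution is supported on $\mathcal N_{\ell+1}$ and does not change during the life of $w$. Put
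$$h^*(x)=\mathbb E_r\,\mathbb E_{y\sim\nu_r}\,\varphi_r\big(y+A_r(x-b_w)\big).$$
Apply the net property with $u=y+A_r(x-b_w)$, and average over $y\sim\mu^v_r$ and $r$. With (5), this gives
$$|h^*(x)-h_v(x)|\le\eta+\frac{\eta}{2\bar f}\,h_v(x)\le2\eta.$$
By (4), every record of $w$ therefore satisfies
$$\sigma\big(h^*(x)-h_w(x)\big)\ge\eta.\tag{6}$$

Consider the potential $\Phi=\mathbb E_r\,\mathrm{KL}(\nu_r\,\|\,\mu_r^w)\ge0$. Initially $\mu^w_r$ is uniform on $\mathcal N_{\ell+1}\subseteq\mathcal N_L$, so $\Phi\le d$.

Let $g_r(y)=\varphi_r(y+A_r(x-b_w))\in[0,1]$. Appending the record changes the divergence for seed $r$ by
$$-\eta\sigma\,\mathbb E_{\nu_r}g_r+\ln\mathbb E_{\mu_r^w}e^{\eta\sigma g_r}\ \le\ -\eta\sigma\big(\mathbb E_{\nu_r}g_r-\mathbb E_{\mu_r^w}g_r\big)+\eta^2/8,$$
by Hoeffding's lemma. Averaging over $r$ and using (6), each record decreases $\Phi$ by at least $\eta^2/2$. So $w$ receives at most $2d/\eta^2\le K$ records.

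**Space.** Each of the $L+1$ nodes has $k=O(K\eta^{-2}\log^{3/2}(m/\alpha\delta))$ seeds and stores $O(Ks)$ bits per seed. The total is $O(sd^2\eta^{-6}L\log^{3/2}(m/\alpha\delta))$, which is within the stated bound. ∎

## 4. Proof of Theorem 1

Let $z_0<\dots<z_{2^s-1}$ be the possible fixed-point outputs, and put $z_{-1}=-\infty$. Append to $x$ one coordinate $u$, which our algorithm controls and which is sketched exactly modulo $2^s$. On $G\times\mathbb Z_{2^s}$ define
$$\varphi_r(y,u)=\mathbf 1[\mathrm{Dec}_r(y)\le z_u].$$
Then $f(x,u)=\Pr_r[\mathrm{Dec}_r(A_rx)\le z_u]$.

Apply Theorem 5 with $ms$ rounds, $\alpha=1/10$, $\bar f=1$, no promise, and the whole group as the net. Then $d=O(s)$, so the space is $O(s^3\log^9(ms/\delta))$.

After each stream update, binary search over $u$, comparing the tracker's answers with $1/2$. This takes $s$ queries. The adversary and the search together form an adversary for Theorem 5, so with probability at least $1-\delta$ all answers are accurate.

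The search then ends at an index $u$ with $f(x,u)\ge0.4$ and $f(x,u-1)\le0.6$, where $f(x,-1)$ is read as $0$. We output $z_u$.

Each of the events $\mathrm{Dec}_r(A_rx)\le z_u$ and $\mathrm{Dec}_r(A_rx)\ge z_u$ has probability at least $0.4>1/3$. So each contains a seed on which the sketch is correct. The interval $I(x)$ therefore contains a point at most $z_u$ and a point at least $z_u$. Hence $z_u\in I(x)$. ∎

**Mergeable sketches.** When the net is all of $G$, the proof uses neither commutativity nor inverses. Read $A_r(x-b)$ as the sketch of the stream segment since the node's creation, and $z_r$ as the sketch of the segment between the creations of $v$ and $w$. Theorem 1 thus holds for sketches with values in any finite monoid, provided the sketch of a concatenation is the product of the sketches.

**Search problems.** The theorem cannot extend to arbitrary search problems. Finding a nonzero coordinate has a polylogarithmic sketch. A robust algorithm for it needs $\Omega(n)$ bits, because repeatedly deleting the reported coordinate recovers an arbitrary $x\in\{0,1\}^n$ from its memory.

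## 5. Large moments: proof of Theorem 2

Constants in this section may depend on $p$, and we assume $\varepsilon$ is small. We use a precision-sampling sketch in the style of [AKO11, And17]. The sketch is large, but up to small noise it is very sparse, so it has a net with polylogarithmic $d$.

Fix a power of two $T\le(nm)^{O(1)}$, and let $X_T=\{x:\|x\|_p\le T\}$. We first build a tracker that estimates $\|x\|_p^p/T^p$ to additive error $O(\varepsilon)$ on queries in $X_T$.

### 5.1 The sketch

Let $L=\lceil\log_2m\rceil$ and $\Lambda=\lceil C\ln(nm/\varepsilon)\rceil$ for a large constant $C$. Set
$$\zeta=\frac{\varepsilon}{4(5L+2)},\quad\tau=\frac{\zeta}{8\Lambda^2},\quad\kappa=\lceil2e(2/\tau)^p\rceil,\quad B=(L+1)\kappa+1,\quad W=2^\Lambda.$$
Let $D$ be the least power of two with
$$D\ge\frac{4p}{p-2}\cdot\frac{n^{1-2/p}}{\tau^2}+\frac{B\kappa^2}{\varepsilon}.$$

We will apply Theorem 5 with $\alpha=\varepsilon/B$ and $\bar f=2/B$, so that $\eta/(2\bar f)=\zeta$. Call a quantity *negligible* if it is at most $(n\Lambda/\varepsilon)^{O(1)}2^{-\Lambda}$, with exponent independent of $C$. For large $C$, each negligible quantity below is less than $\eta/4$.

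The seed specifies $\kappa$-wise independent triples $(j_i,\xi_i,U_i)$ for $i\in[n]$, each uniform on $[D]\times\{\pm1\}\times[W]$. Let $\omega_i$ be $(W/U_i)^{1/p}$ rounded down to a multiple of $1/W$. Then
$$\Pr[\omega_i>u]\le u^{-p}\ \ (u>0),\qquad\Pr[\omega_i>u]\ge u^{-p}-O(1/W)\ \ (u\ge1).\tag{7}$$
In particular, $\mathbb E\,\omega_i^2\le p/(p-2)$. Define
$$v_i=\xi_i\omega_ix_i/T,\qquad(A_rx)_j=\sum_{i:\,j_i=j}v_i.$$

Entries are multiples of $1/(WT)$, and we reduce them modulo $Q=8nW$. This defines $G$ and gives $s=O(D\Lambda)$. For an entry $y$, let $|y|$ be its distance to the nearest multiple of $Q$. No wraparound occurs for sketches of vectors with $\|x\|_p\le2T$.

The decoder is
$$\varphi(y)=\min\Big\{1,\ \frac1B\sum_{j=1}^D\psi(y_j)\Big\},\qquad\psi(y_j)=\min\{1,\ e^{\Lambda(|y_j|-2)}\}.$$
It has two properties:

- **(P1)** If $|y_j|\le1$, then $\psi(y_j)\le e^{-\Lambda}$.
- **(P2)** Moving each entry by at most $4\Lambda\tau$ multiplies each $\psi(y_j)$, and hence $\varphi(y)$, by a factor in $[e^{-\zeta/2},e^{\zeta/2}]\subseteq[1-\zeta,1+\zeta]$.

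Call $i$ *large* if $|v_i|>\tau$, and *small* otherwise.

**Lemma 6.** *Fix $x$ with $\|x\|_p\le2T$. Except with negligible probability, at most $\kappa$ indices are large, and in every bucket $j$ the small terms have a sum of magnitude at most $4\Lambda\tau$.*

*Proof.* By (7), the expected number of large indices is at most $\lambda_0=(2/\tau)^p$. By $\kappa$-wise independence, the probability that at least $\kappa$ indices are large is at most $\lambda_0^\kappa/\kappa!\le2^{-\kappa}$. Note that $\kappa\ge2\Lambda$.

Fix a bucket $j$, and let $Y_i=v_i\mathbf 1[i\text{ is small and }j_i=j]$. These variables are symmetric and bounded by $\tau$. Since $\|x\|_2^2\le n^{1-2/p}\|x\|_p^2$, the choice of $D$ gives $\sum_i\mathbb EY_i^2\le\tau^2$. So $\sum_i\mathbb E|Y_i|^b\le\tau^b$ for all $b\ge2$.

Expand $\mathbb E(\sum_iY_i)^{2\Lambda}$, grouping terms by the partition of the $2\Lambda$ factors into blocks with equal indices. A partition with an odd block contributes $0$. Any other partition contributes at most $\tau^{2\Lambda}$. There are at most $(2\Lambda)^{2\Lambda}$ partitions, so Markov's inequality gives $\Pr[|\sum_iY_i|>4\Lambda\tau]\le4^{-\Lambda}$. Take a union bound over the buckets. ∎

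Let $\mathcal N$ consist of the elements of $G$ with at most $\kappa$ nonzero entries. Apply Lemma 6 to $x-x'$, and let $z$ be the sketch of the large terms alone. By (P2), $\mathcal N$ is an $(\eta,\zeta)$-net for $X_T$. The set $\mathcal N_\ell$ consists of the elements with at most $\ell\kappa$ nonzero entries, so $d=O(L\kappa\Lambda)$.

**Lemma 7.** *Let $c=\int_1^2\psi'(u)u^{-p}\,du\in[2^{-p-1},1]$. For all $x\in X_T$,*
$$Bf(x)=c\,\|x\|_p^p/T^p\pm O(\varepsilon).$$

*Proof.* Since $|x_i|\le T$, (7) and (P1) give
$$\mathbb E\psi(v_i)=\int_1^2\psi'(u)\Pr[|v_i|>u]\,du\pm e^{-\Lambda}=c\,|x_i|^p/T^p\pm O(1/W).$$
So $V=\sum_i\psi(v_i)$ has mean $c\|x\|_p^p/T^p$, up to a negligible error. We compare $V$ with $B\varphi(A_rx)$ in three cases.

- The event of Lemma 6 holds and no two large indices share a bucket. Then (P1) and (P2) give $B\varphi(A_rx)=(1\pm\zeta)V$, up to a negligible error.
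- The event holds but two large indices share a bucket. This has probability at most $\lambda_0^2/D\le\varepsilon/B$, and both quantities are then at most $B$.
- The event fails. This has negligible probability, and both quantities are at most $B+n$.

Taking expectations proves the lemma. ∎

In particular, $f\le2/B$ on $X_T$. Theorem 5 now gives the required tracker, in space
$$s\,d^2\alpha^{-6}\,\mathrm{poly}(\Lambda)=n^{1-2/p}(\Lambda/\varepsilon)^{O(p)}.$$

### 5.2 Removing the promise

Run one tracker for each $T=1,2,4,\dots,T_{\max}$, where $T_{\max}=(nm)^{O(1)}$ bounds $\|x\|_p$ throughout the stream. Rescale the accuracy so that each has additive error at most $\varepsilon'=2^{-p}\varepsilon/3$. Choose their failure probabilities to sum to at most $1/(nm)$. Every tracker receives every update, but we query them selectively.

After an update, start at $T=T_{\max}$. Query tracker $T$ to obtain an estimate $E$ of $\|x\|_p^p/T^p$.

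- If $T=1$, then $F_p\in\{0,1\}$. Output $E$ rounded to the nearest integer.
- Otherwise, if $E\le2^{-p}-\varepsilon'$, then $x\in X_{T/2}$. Continue with $T/2$.
- Otherwise $\|x\|_p^p/T^p\ge2^{-p}-2\varepsilon'\ge2^{-p}/3$. Output $ET^p$, which has relative error at most $\varepsilon$.

If no tracker fails, then by induction every query respects its tracker's promise and every output is correct.

### 5.3 Running time

It remains to achieve (1) in polynomial time. For a given seed, a node at level $\ell$ holds $u^{(0)}=A_r(x-b)$ and at most $K$ elements $u^{(i)}=A_rq_i$. Each is the sketch of a vector of norm at most $2T$. By Lemma 6, for all but a negligible fraction of seeds, each has at most $\kappa$ entries of magnitude above $1$. If this fails, return $\tilde H_x(r)=0$. This changes the mean negligibly.

Otherwise, for every $y\in\mathcal N_\ell$ and every $i$,
$$\sum_j\psi(y_j+u_j^{(i)})\le(L+1)\kappa+De^{-\Lambda}\le B.$$
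So the truncation in $\varphi$ is inactive, and $\varphi(y+u^{(i)})$ is a sum over coordinates. Hence $\mu_r$ is a product measure conditioned on having at most $\ell\kappa$ nonzero entries, and $H_x(r)$ is the expectation under $\mu_r$ of a sum over coordinates.

Compute this expectation by dynamic programming over $j=1,\dots,D$. For each possible number of nonzero entries so far, keep the total weight and the weighted partial sum. Each coordinate has $QWT=\mathrm{poly}(nm/\varepsilon)$ values. All terms are nonnegative, so floating-point numbers of $O(\Lambda)$ bits suffice. The time is polynomial and the working space is $(\Lambda/\varepsilon)^{O(p)}$. This proves Theorem 2. ∎

## 6. Lower bounds: proof of Theorem 3

We follow the plan of [KMNS21]: encrypt the queries of a fingerprinting attack [SU15], and then use a compression argument. To obtain a problem with a linear sketch, we use Raz's parity cipher [Raz16]. Its linearity lets the adversary refresh ciphertexts by additive updates without remembering them. Notation in this section is independent of the earlier sections, apart from $s$, $n$, $m$ and $x$.

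**Raz's theorem [Raz16].** *There is $\gamma>0$ with the following property. Let $z$ be uniform in $\mathbb F_2^k$. A branching program of width at most $2^{k^2/25}$ and length at most $2^{\gamma k}$, reading samples $(\alpha,\langle\alpha,z\rangle)$ with independent uniform $\alpha\in\mathbb F_2^k$, outputs $z$ with probability $O(2^{-\gamma k})$.*

### 6.1 The problem

Let $k$ be large. Let $N$ be a power of two within a factor of two of $c_0k^2/\log k$, for a small constant $c_0>0$. Read $x$ modulo $2$ as $N$ blocks
$$(e_i,z_i,a_i,c_i)\in\mathbb F_2\times\mathbb F_2^k\times\mathbb F_2^k\times\mathbb F_2.$$
The task is to estimate, to additive error $1/200$,
$$g(x)=\frac1N\,\#\{i:\ e_i=1\text{ and }c_i\oplus\langle a_i,z_i\rangle=1\}.$$
Storing $O(1)$ random blocks is a linear sketch for this problem with $s=\Theta(k)$.

Suppose a robust algorithm uses $w<N/8$ bits, including a step counter. We allow it free access to an unlimited random string.

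### 6.2 The adversary

The adversary draws independent uniform keys $z_1,\dots,z_N$ and a uniform set $S\subseteq[N]$ of size $N/2$. It inserts $e_i=1$ and the key $z_i$ into block $i$ only for $i\in S$. After this set-up it never looks at $S$ again.

It keeps a set $C$ of *accused* indices, initially empty. It runs $N/4$ stages of $R=N^3$ rounds each, and resets all scores to $0$ at the start of each stage. A round proceeds as follows.

1. Draw $\pi$ uniformly from $[0,1]$. For $i\notin C$, draw independent bits $q_i,q_i'\sim\mathrm{Bernoulli}(\pi)$. For $i\in C$, set $q_i=0$.
2. For every $i$, draw a fresh uniform $\alpha_i\in\mathbb F_2^k$. Add $\alpha_i$ to $a_i$, and add $\langle\alpha_i,z_i\rangle\oplus q_i\oplus q_i^{\rm old}$ to $c_i$. Here $q^{\rm old}_i$ is the previous round's bit, initially $0$. Now $g(x)=\frac1N\sum_{i\in S}q_i$.
3. Let $\rho=1/2-|C|/N\ge1/4$. Set $Y=1$ if the algorithm's current answer is at least $\rho/2$, and $Y=0$ otherwise. Add $Y(q_i-q_i')$ to the score of each $i\notin C$.

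At the end of a stage, add an unaccused index of highest score to $C$. The stream has length $\mathrm{poly}(k)$.

**Lemma 8.** *With probability $1-o(1)$, no index outside $S$ ends any stage with score at least $N^2/10$.*

*Proof.* Fix $S$ and $i\notin S$. The experiment depends on $z_i$ only through one sample $(\alpha_i,\langle\alpha_i,z_i\rangle)$ per round. Fix all other randomness. The experiment is then a branching program reading these samples.

Its state consists of the algorithm's memory, the set $C$, the scores, the previous bits $q$, and a flag recording whether $i$ has ended a stage with score at least $N^2/10$. This is $w+O(N\log N)\le k^2/25$ bits when $c_0$ is small.

Let $V$ be the state after any given number of rounds. Raz's theorem gives $\mathbb E_V\max_z\Pr[z_i=z\mid V]\le2^{-\Omega(k)}$. By Cauchy–Schwarz and Parseval, for a fresh uniform $\alpha$,
$$\mathbb E_{V,\alpha}\Big|\mathbb E\big[(-1)^{\langle\alpha,z_i\rangle}\mid V,\alpha\big]\Big|\le\Big(\mathbb E_V\sum_z\Pr[z_i=z\mid V]^2\Big)^{1/2}\le2^{-\Omega(k)}.$$
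Thus the next sample is $2^{-\Omega(k)}$-close to uniform, jointly with $V$.

Consider the ideal experiment in which every bit $\langle\alpha_i,z_i\rangle$ is replaced by a fresh uniform bit. By induction over the $\mathrm{poly}(k)$ rounds, the final states of the two experiments are within total variation distance $2^{-\Omega(k)}$. This remains true after averaging over the randomness we fixed.

In the ideal experiment, $Y$ is independent of $(q_i,q_i')$ given $\pi$ and the past. So the score of $i$ is a martingale with increments bounded by $1$. By Azuma's inequality, it ends a given stage at $N^2/10$ or more with probability at most $e^{-N/200}$. Take a union bound over stages and indices. ∎

**Lemma 9.** *With probability $1-o(1)$, the following holds for every stage. If $C\subseteq S$ at its start and the algorithm is correct throughout it, then some unaccused index ends it with score at least $N^2/10$.*

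*Proof.* We use the fingerprinting identity, as in [BSU17]. Fix the past and all randomness of the current round other than $\pi,q,q'$. Then $Y$ is a function of $(q_i)_{i\notin C}$. Let $P(\pi)=\mathbb E[Y\mid\pi]$. Differentiating this polynomial gives
$$\mathbb E\Big[Y\sum_{i\notin C}(q_i-q_i')\ \Big|\ \pi\Big]=\pi(1-\pi)P'(\pi).$$
Integration by parts gives $\int_0^1\pi(1-\pi)P'(\pi)\,d\pi=\int_0^1(2\pi-1)P(\pi)\,d\pi$. Hence the variables
$$Z=Y\Big(\sum_{i\notin C}(q_i-q_i')-(2\pi-1)\Big)$$
are martingale differences bounded by $N+1$.

By the Azuma and Hoeffding inequalities, the following hold in every stage, except with total probability $o(1)$:

- the sum of $Z$ over the stage is at least $-R/40$;
- the sum of $(2\pi-1)_+$ over the stage, which has mean $R/4$, is at least $9R/40$;
- if $C\subseteq S$, then $|g(x)-\pi\rho|\le1/200$ in every round.

Suppose $C\subseteq S$ and the algorithm is correct. Its answer is then within $1/100$ of $\pi\rho$. Since $\rho\ge1/4$, we get $Y=\mathbf 1[\pi>1/2]$ whenever $|2\pi-1|>1/10$. So $Y(2\pi-1)\ge(2\pi-1)_+-1/10$ in every round.

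The total score is therefore at least $9R/40-R/10-R/40=R/10$. Some index has score at least $R/(10N)=N^2/10$. ∎

**Proof of Theorem 3(a).** By the two lemmas and induction over the stages, with probability at least $2/3-o(1)$ the final set $C$ is a subset of $S$ of size $N/4$.

Now fix all randomness except $S$. The final $C$ is determined by the algorithm's memory after the set-up, so it takes at most $2^w$ values. A fixed set of size $N/4$ lies in $S$ with probability at most $2^{-N/4}$. Thus $\Pr[C\subseteq S]\le2^{w-N/4}=o(1)$, a contradiction. So $w\ge N/8=\Omega(s^2/\log s)$. ∎

**Proof of Theorem 3(b).** One-way functions yield a one-bit pseudorandom function $\mathrm{PRF}_z(a)$. Use it in place of $\langle a,z\rangle$ in the definition of $g$, and let $N$ be an arbitrarily large polynomial in $k$. Then $s\le k^{O(1)}$, with exponent independent of the choice of $N$.

In round $t$, the adversary sets $(a_i,c_i)$ to $(t,\mathrm{PRF}_{z_i}(t)\oplus q_i)$. Sampling $\pi$ to $k$ bits changes all probabilities negligibly, so the whole experiment runs in polynomial time.

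For $i\notin S$, the experiment needs only oracle access to $\mathrm{PRF}_{z_i}$. Replacing it by a random function gives the ideal experiment of Lemma 8 and changes the probability of the flag negligibly. So Lemma 8 holds. The rest of the proof is unchanged and gives $w\ge N/8$. Choose $N$ so that this exceeds $2s^c$. ∎

## 7. What remains open

Up to polylogarithmic factors, the worst-case space needed to make an $s$-bit linear sketch robust lies between $s^2$ and $s^3$. We have not determined the exponent. We have also not optimized the dependence on $\varepsilon$ and $\log nm$ in Theorem 2. For $p=2$, the optimal dependence on $\varepsilon$ is known [G26c].
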